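\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}\newcommand{\EE}{\mathbb E}
\newcommand{\X}{\mathscr X}\newcommand{\Y}{\mathscr Y}
\newcommand{\cS}{\mathcal S}\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\bs}{\mathbf s}\newcommand{\br}{\mathbf r}\newcommand{\be}{\mathbf e}
\newcommand{\bq}{\mathbf q}\newcommand{\bw}{\mathbf w}\newcommand{\bv}{\mathbf v}
\newcommand{\one}{\mathbf 1}\newcommand{\e}{\varepsilon}\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\inj}{inj}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\KL}{KL}

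\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Effective weighted equidistribution for self-similar measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\theta$ be a Bernoulli measure for a finite irreducible system of contracting similarities of $\R^d$, placed on a horospherical orbit in $\SL_{d+1}(\R)/\Gamma$. We prove that its translates equidistribute at an exponential rate along every ray in the expanding cone of diagonal matrices. No rationality, separation, common contraction ratio or product structure is assumed, and rotations are allowed. If the rotation parts generate a finite group, we obtain an effective statement on the whole cone, walls included, for the orbit of $\Z^{d+1}$. This extends the theorem of Khalil, Luethi and Weiss on rational carpets and makes it effective. We deduce a weighted Khintchine theorem for $\theta$ and, for finite rotation groups, Gallagher's multiplicative theorem. The main ingredient is an entropy inequality, which shows that a random walk in a corner copy of $\SL_{k+1}(\R)$ preserves full dimension at a fixed scale for a long time.
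\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the rate at which self-similar measures equidistribute in the space of lattices when they are translated by diagonal matrices with unequal entries. The estimates are applied to weighted and multiplicative approximation on fractals. Our starting point is a theorem of Khalil, Luethi and Weiss \cite{KLW}; the closest later works are \cite{BHZ2,AG,Zh}.

Let $\Phi=\{\phi_i\}_{i\in\mathcal A}$ be a finite collection of maps of $\R^d$,
\[
\phi_i(\bs)=\varrho_iO_i\bs+b_i,\qquad 0<\varrho_i<1,\quad O_i\in \mathrm O(d),\quad b_i\in\R^d .
\]
We assume throughout that $\Phi$ is \emph{irreducible}: no proper affine subspace is invariant under all the $\phi_i$. Given a probability vector $(p_i)$ with positive entries, the \emph{Bernoulli measure} $\theta$ is the unique probability measure with $\theta=\sum p_i\phi_{i*}\theta$. The group $\cO$ generated by the $O_i$ is the \emph{rotation group} of $\Phi$.

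Let $G=\SL_{d+1}(\R)$, and let $\X_{d+1}=G/\SL_{d+1}(\Z)$ be the space of unimodular lattices. For $\bs,t\in\R^d$ put
\[
u(\bs)=\begin{pmatrix}\mathrm{Id}&\bs\\0&1\end{pmatrix},\qquad
\Lambda_\bs=u(\bs)\Z^{d+1},\qquad
a_t=\diag\big(e^{t_1},\dots,e^{t_d},e^{-t_1-\dots-t_d}\big),
\]
and write $|t|=\sum|t_i|$ and $\lfloor t\rfloor=\min t_i$. For a smooth function $f$ on a homogeneous space, $\int f$ is its integral against the invariant probability measure, and $\cS(f)$ is the sum of the supremum norms of its derivatives of order at most $\ell$. Here $\ell$ is a large integer depending only on $d$. The injectivity radius at $z$, truncated at $1$, is $\inj(z)$.

\begin{thm}\label{thm:general}
Let $\theta$ be as above and let $\Gamma$ be a lattice in $G$. There are $C,c>0$ such that for all $t\in\R^d_{\ge0}$, all $z\in G/\Gamma$ and all smooth $f$,
\[
\Big|\int f(a_tu(\bs)z)\,d\theta(\bs)-\int f\Big|\le C\,\cS(f)\inj(z)^{-1}\exp\big(-c\lfloor t\rfloor+C|t|^{2/3}\big).
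\]
\end{thm}

Thus the rate is exponential along every ray in $\R^d_{>0}$, and more generally outside a neighborhood of the walls of width $O(|t|^{2/3})$. The second theorem reaches the walls.

\begin{thm}\label{thm:walls}
Suppose that $\cO$ is finite. There are $C,c>0$ such that for all $t\in\R^d_{\ge0}$ and all smooth $f$ on $\X_{d+1}$,
\begin{equation}\label{eq:lebesgue}
\Big|\int f(a_t\Lambda_\bs)\,d\theta(\bs)-\int_{[0,1]^d}f(a_t\Lambda_\bs)\,d\bs\Big|\le C\,\cS(f)\,e^{-c|t|},
\end{equation}
and consequently
\begin{equation}\label{eq:fullcone}
\Big|\int f(a_t\Lambda_\bs)\,d\theta(\bs)-\int f\Big|\le C\,\cS(f)\,e^{-c\lfloor t\rfloor}.
\end{equation}
\end{thm}

Since $a_t\Lambda_\bs$ always contains $e^{t_i}\be_i$, the bound \eqref{eq:fullcone} is optimal apart from the constants.

In \cite[Thm.~1.1]{KLW}, convergence without a rate is proved for \emph{carpets}, that is, for maps $\bs\mapsto\varrho\bs+b_i$ with one rational ratio $\varrho$ and rational translations, along sequences satisfying a uniform non-divergence condition. That condition forces $\lfloor t\rfloor\to\infty$, as one sees by testing it on lattices containing a short multiple of $\be_i$. So Theorem \ref{thm:walls} contains that result. It also covers the two examples left open in \cite[\S3.1]{KLW}, the Koch snowflake and irrational translates of the Sierpi\'nski carpet.

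For Lebesgue measure, \eqref{eq:fullcone} is due to Kleinbock and Margulis \cite{KM12}. For fractal measures and equal weights $t_1=\dots=t_d$, effective results were obtained under additional hypotheses in \cite{KL,DJ}, and then for all self-similar measures by B\'enard, He and Zhang \cite{BHZ1,BHZ2}. Their theorem is an input to ours. Shao \cite{Sh} extended it to $C^{1+\alpha}$ images.

For unequal weights, the effective results we know of all concern product measures. Aggarwal and Gorodnik \cite{AG} treat products of self-similar measures on $\R$, each with a single contraction ratio, for $t$ in a closed subcone of $\R^d_{>0}$. Zhang \cite{Zh} treats arbitrary products of self-similar measures on $\R$ (which need not be self-similar), on the whole cone and with any base point. Both arguments rescale the coordinates separately, which is not possible for the Sierpi\'nski carpet or the Menger sponge.

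One expects that the term $|t|^{2/3}$ in Theorem \ref{thm:general} can always be removed. We prove this only in the setting of Theorem \ref{thm:walls}, that is, for finite $\cO$ and $z=\Z^{d+1}$.

\subsection{Applications to Diophantine approximations}
A \emph{weight vector} is $\sigma\in\R^d_{>0}$ with $|\sigma|=1$. We write $\langle y\rangle$ for the distance from $y$ to $\Z$.

\begin{thm}\label{thm:dioph}
Let $\theta$ be as above, let $\sigma$ be a weight vector, and let $\Psi:\N\to(0,1]$ be non-increasing.
\begin{enumerate}
\item The set of $\bs$ for which $\max_i\langle qs_i\rangle^{1/\sigma_i}<\Psi(q)$ for infinitely many $q\in\N$ has $\theta$-measure $0$ if $\sum\Psi(q)<\infty$, and $\theta$-measure $1$ otherwise.
\item The set of $\bs$ for which $\prod_i\langle qs_i\rangle<\Psi(q)$ for infinitely many $q\in\N$ has $\theta$-measure $1$ if $\sum\Psi(q)(\log q)^{d-1}=\infty$. If this series converges and $\cO$ is finite, it has $\theta$-measure $0$.
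\item For $\theta$-a.e.\ $\bs$, the trajectory $(a_{T\sigma}\Lambda_\bs)_{T>0}$ visits every nonempty open set at arbitrarily large times.
\end{enumerate}
\end{thm}

Part (1) is known for product measures \cite{AG,Zh}, together with counting results that we do not pursue. Part (2) is the analogue of Gallagher's theorem \cite{Ga}; Chow and Yu \cite{CY} obtained such analogues for certain missing-digit measures by Fourier analysis. Part (3) implies that almost no point is weighted Dirichlet improvable for any norm, which extends \cite[Thm.~1.2]{KLW} to all $\Phi$.

\subsection{Organization of the paper}
We sketch the argument in \S\ref{sec:outline} and collect known tools in \S\ref{sec:prelim}. In \S\ref{sec:def} we define the deficiency of a measure and state the main inequality, Theorem \ref{thm:step}. Theorem \ref{thm:general} is deduced from it in \S\ref{sec:deduce}, and the Diophantine applications are derived in \S\ref{sec:dioph}. Theorem \ref{thm:step} is proved in \S\ref{sec:step}, and Theorem \ref{thm:walls} in \S\ref{sec:walls}.

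\section{Outline of the Proof}\label{sec:outline}

This section is informal. Suppose $t_1\ge\dots\ge t_d$. By the spectral gap, it is enough to show that shortly before time $t$ the translated measure has almost full dimension at a scale $e^{-r}$ with $r\asymp t_d$. This way of concluding goes back to Venkatesh \cite{V}, and is used in \cite{KL,BH,BHZ2}. At time $(t_d,\dots,t_d)$, full dimension follows from \cite{BHZ2}. We have to carry it from there to $t$, over a distance much larger than $r$.

\subsection*{The role of the groups $H_k$}
We move in the directions $(1,\dots,1,0,\dots,0)$, with $k$ ones, for $k=d-1,\dots,1$. On such a segment the new digits of $\bs$ are visible only in the first $k$ coordinates. As in \cite{SW}, the motion is then a random walk, here in a subgroup $H_k\cong\SL_{k+1}(\R)$. The same chain of subgroups is used in \cite{Zh} to prove recurrence. A walk in $H_k$ need not equidistribute, and we only show that it does not destroy dimension.

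\subsection*{Why no scale is lost}
A step of length $m$ pulls a ball back to a thin box in a random position. Entropy is submodular, so several such boxes can be traded for balls; this is the idea behind Shearer's inequality and the subcritical multislicing of B\'enard and He \cite{BH}. We perform the trade explicitly, and find that in each isotypic component of the Lie algebra the logarithm of the radius changes by a random amount of size $m$ and \emph{mean zero}. After $J$ steps the scale has therefore moved by only $m\sqrt J$, while the errors add up to $O(J)$. With $mJ\approx|t|$, both can be made $O(|t|^{2/3})$. To obtain exponentially small errors, we run the argument after conditioning on the exceptional event.

\subsection*{The walls}
On a wall the translates lie in a torus bundle over $\X_{k+1}$. If $\cO$ is finite, projections of $\theta$ are self-similar and the base equidistributes. A nonzero Fourier mode of the fibers is then small unless the fiber measures are granular, in the sense familiar from \cite{BFLM}, at a long sequence of times. The main inequality rules this out. For Lebesgue measure, effective equidistribution in such bundles is studied in \cite{St,Ki}.

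\section{Preliminaries}\label{sec:prelim}

The letters $C,c$ denote positive constants which may change from line to line. They depend only on $\Phi$, $(p_i)$, the ambient space, and parameters that have already been fixed. Metrics on groups are right-invariant. We use freely that $\cS(f\circ g)\le C\|g\|^C\cS(f)$, and that the indicator of a set has a smooth majorant with values in $[0,1]$, supported in the $\e$-neighborhood of the set, with $\cS\le C\e^{-C}$.

\subsection{Words and non-concentration}
Let $\omega\in\mathcal A^\N$ be a random word with the Bernoulli law $\PP$. For a finite word $w=w_1\cdots w_j$ write
\[
\phi_w=\phi_{w_1}\circ\dots\circ\phi_{w_j}:\ y\mapsto\varrho_wO_wy+b_w .
\]
Let $\omega|\tau$ be the shortest prefix $w$ of $\omega$ with $\varrho_w\le e^{-\tau}$. The point $\bs=\lim_\tau b_{\omega|\tau}$ has law $\theta$. For $\tau\ge0$ we have $|\bs-b_{\omega|\tau}|\le Ce^{-\tau}$, and $\varrho_{\omega|\tau}\asymp e^{-\tau}$ takes at most $C(1+\tau)^C$ values. Given $\omega|\tau=w$, the point $\phi_w^{-1}\bs$ has law $\theta$, and for $\tau'\geq\tau$ we have $\omega|\tau'=wv$ with $v$ distributed as $\omega|(\tau'+\log\varrho_w)$. In particular, the law of $v$ depends on $w$ only through $\varrho_w$.

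The next lemma is known, cf.\ \cite[\S4]{BHZ2}; we include a short proof.

\begin{lem}\label{lem:poly}
Given $j$ and a bound on the degree, there are $C,\alpha>0$ such that every polynomial $P\neq0$ on $(\R^d)^j$ satisfies $\theta^{\otimes j}\{|P|<\e\|P\|\}\le C\e^\alpha$. If $\theta$ is replaced by the law of $b_{\omega|\tau}$, the bound is $C(\e+e^{-\tau})^\alpha$.
\end{lem}

\begin{proof}
Let $j=1$ and $\mathcal K=\operatorname{supp}\theta$. Suppose a nonzero $P$ vanishes on $\mathcal K$, and take it of minimal degree. Then $\nabla P(y)\ne0$ for some $y\in\mathcal K$. Along the prefixes $w$ of a coding of $y$, the functions $\varrho_w^{-1}P\circ\phi_w$ accumulate on a nonconstant affine function vanishing on $\mathcal K$. This contradicts irreducibility.

By compactness there are therefore $q\in\N$ and $c\in(0,1)$ such that, for each $P$, we have $|P|\ge c\|P\|$ on $\phi_v\mathcal K$ for some word $v$ of length $q$, and $\|P\circ\phi_v\|\ge c\|P\|$ for all words $v$ of length $q$. So $g(\e)=\sup_P\theta\{|P|<\e\|P\|\}$ satisfies $g(\e)\le(1-\min p_i^q)g(\e/c)$ for $\e\le c$, which gives the claim.

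For $j>1$, the case $j=1$ shows that $\|P(y_1,\cdot)\|\ge\e^{1/2}\|P\|$ outside a set of measure $C\e^{\alpha/2}$, and we use induction. The last assertion follows from $|\bs-b_{\omega|\tau}|\le Ce^{-\tau}$.
\end{proof}

\subsection{Subgroups and the spectral gap}
For $1\le k\le d$ let $I_k=\{1,\dots,k,d+1\}$ and $H_k=\SL(\R^{I_k})\subset G$. Let $N_k$ be the abelian unipotent group whose Lie algebra is spanned by the elementary matrices $E_{ab}$ with $a\notin I_k$, $b\in I_k$. The group $L_k=H_kN_k$ contains $u(\R^d)$, and $\Y_k=L_k\Z^{d+1}$ is a closed orbit of finite volume. Note that $L_d=H_d=G$. Let $\pi_k:\R^d\to\R^k\subset\R^d$ be the projection to the first $k$ coordinates, let $\one_k=\be_1+\dots+\be_k$, and put $a_k(m)=a_{m\one_k}$.

Below, $\Y=L_k/\Gamma$ denotes either $\Y_k$ or, when $k=d$, the quotient of $G$ by any lattice. By reduction theory, $\{\inj<\e\}$ has measure at most $C\e^c$.

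The group $H_k$ has no almost invariant vectors in $L^2_0(\Y)$. On $N_k$-invariant functions this is the spectral gap for lattices in simple groups. On their orthogonal complement it is Kazhdan's argument: almost invariant vectors would produce an $H_k$-invariant probability measure on the projective space of the dual of $N_k$. Hence, by \cite[\S2.4]{KM96},
\begin{equation}\label{eq:mixing}
|\langle f_1\circ g,f_2\rangle|\le C\|g\|^{-c}\cS_2(f_1)\cS_2(f_2)\qquad(g\in H_k)
\end{equation}
for $f_1,f_2$ of mean zero, where $\cS_2\le\cS$ is the $L^2$ Sobolev norm of order $\ell$.

\begin{lem}\label{lem:gap}
Let $Y\in\R^k$ be a random vector with $|Y|\leq C$, whose first coordinate lies in any given interval of length $e^{-m}$ with probability at most $Ce^{-\alpha m}$. Let $\psi$ be a random variable with $|\psi|\le1$, and let $\int f=0$. Then $F(x)=\EE[\psi f(a_k(m)u(Y)x)]$ satisfies $\cS(F)\le Ce^{Cm}\cS(f)$ and $\|F\|_2\le Ce^{-\beta m}\cS(f)$, where $\beta>0$ depends only on $\alpha$ and $\Y$.
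\end{lem}

\begin{proof}
The first bound is clear. If $Y'$ is an independent copy of $Y$, then
\[
\|F\|_2^2\le\EE\,\big|\langle f\circ u(e^{(k+1)m}(Y-Y')),f\rangle\big| .
\]
Apply \eqref{eq:mixing} on the event $|Y-Y'|\ge e^{-m}$.
\end{proof}

\subsection{Equal weights}
We use the following theorem of B\'enard, He and Zhang.

\begin{thm}[{\cite[Thm.~1.3]{BHZ2}}]\label{thm:BHZ}
Consider a random orientation-preserving contracting similarity $y\mapsto\varrho Oy+b$ of $\R^k$ with $\EE(\varrho^{-\e}+|b|^\e)<\infty$ for some $\e>0$, and with no almost surely invariant proper affine subspace. Let $\Gamma$ be a lattice in $H_k$. If $y\mapsto\varrho Oy+b$ now denotes the composition of $N$ independent copies, then for $z\in H_k/\Gamma$,
\[
\Big|\EE f\Big(\diag(O,1)^{-1}a_k\big(\tfrac{-\log\varrho}{k+1}\big)u(b)z\Big)-\int f\Big|\le C\cS(f)\inj(z)^{-1}e^{-cN}.
\]
\end{thm}

We need a version for the prefixes $\omega|\tau$, in which the position is also decoupled from the rotation. The norm $\|\psi\|_{\rm Lip}$ is the supremum norm plus the Lipschitz constant.

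\begin{prop}\label{prop:seed}
Assume either that $k=d$ and $O=\mathrm{Id}$, or that $\cO$ is finite and $O\in\cO$. Let $\Gamma$ be a lattice in $H_k$, let $\mu\ge0$ and $w=\omega|(k+1)\mu$. For $z\in H_k/\Gamma$, $f$ of mean zero, and $\psi$ on $\mathrm O(d)$ with $\|\psi\|_{\rm Lip}\le1$,
\[
\big|\EE\,\psi(O_w)f\big(a_k(\mu)u(\pi_kOb_w)z\big)\big|\le C\cS(f)\inj(z)^{-1}e^{-c\mu}.
\]
\end{prop}

\begin{proof}
Cut $\omega$ into consecutive blocks, each as short as possible with rotation part in $\mathrm{SO}(d)$ (first case) or equal to $\mathrm{Id}$ (second case). The blocks are independent and identically distributed, and their lengths have exponential tails. Through $\pi_kO$ they induce random similarities of $\R^k$ with stationary measure $(\pi_kO)_*\theta$. By Lemma \ref{lem:poly} this measure gives no mass to hyperplanes, so Theorem \ref{thm:BHZ} applies.

Let $m=\e\mu$ with $\e$ small. Let $w'$ consist of the first $N$ blocks and put $\mu'=\mu+\frac{\log\varrho_{w'}}{k+1}$. We choose $N\asymp\mu$ so that $\EE\mu'=2m+O(1)$. By large deviations, $\mu'\in[m,3m]$ outside an event of probability $Ce^{-c\mu}$. In that case $w=w'v$, with $v$ distributed as $\omega|(k+1)\mu'$, and
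\[
a_k(\mu)u(\pi_kOb_w)z=\diag(O_{w'},1)\,a_k(\mu')u(\pi_kOb_v)\,x,
\]
where $x$ is the random point in Theorem \ref{thm:BHZ}. (The first factor is trivial in the second case.)

Replace $O_{w'}$, here and in $\psi(O_{w'}O_v)$, by the nearest point of an $e^{-cm}$-dense set with at most $Ce^{\beta m/2}$ elements. This costs $C\cS(f)e^{-cm}$. The average over $v$ then equals $F(x)$, where $F$ is one of at most $C(1+\mu)^Ce^{\beta m/2}$ functions as in Lemma \ref{lem:gap}. Theorem \ref{thm:BHZ} applied to $|F|^2$ gives
\[
\EE|F(x)|\le C\cS(f)\big(e^{-\beta m}+\inj(z)^{-1}e^{Cm-cN}\big).
\]
Summing over $F$ proves the claim if $\e$ is small enough.
\end{proof}

\subsection{Quantitative nondivergence}

\begin{prop}\label{prop:nondiv}
There are $C,c>0$ such that for every surjective $\Pi:\R^d\to\R^j$ with integer matrix and every $t\in\R^j_{\ge0}$, the lattice $a_tu(\Pi\bs)\Z^{j+1}$ has a nonzero vector shorter than $\e$ with probability at most $C\e^c$.
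\end{prop}

\begin{proof}
The ultrametric space $\mathcal A^\N$ is Besicovitch, its balls are cylinders, and $\PP$ is doubling. By \cite[Thm.~2.2]{Kl}, it suffices to check two properties of $g(\omega)=\|a_tu(\Pi\bs)\bw\|$, uniformly over nonzero $\bw\in\bigwedge^i\Z^{j+1}$, $1\le i\le j$: that $\PP(g<\e\sup_Bg\mid B)\le C\e^\alpha$ for every cylinder $B$, and that $\sup g\ge c$.

The first follows from Lemma \ref{lem:poly}, since $g$ is the norm of an affine function of $\bs$. For the second, the coordinates of $u(y)\bw$ along $\bigwedge^i\R^j$ are affine functions of $y$ with integer coefficients, among which every coordinate of $\bw$ occurs up to sign. So one of them is nonzero. It remains nonzero and integral after composition with $\Pi$, and $a_t$ multiplies it by a factor at least $1$.
\end{proof}

\section{The Deficiency of a Measure}\label{sec:def}

In this section $\Y=L/\Gamma$ is any of the spaces above, and $\mf l$ is the Lie algebra of $L$. The size of the matrices in $L$ plays no role, and in \S\ref{sec:walls} it will differ from $d+1$.

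\subsection{Definition and basic properties}
For a probability measure $\nu$ on $\Y$ and a bounded neighborhood $B$ of the identity in $L$, set
\[
\nu[B;x]=\int\#\{g\in B:gx=x'\}\,d\nu(x').
\]
This is $\nu(Bx)$ counted with multiplicity; counting in this way makes the cusp harmless. For finitely supported $\nu$, put $W(\nu;B)=\int\log\nu[B;x]\,d\nu(x)$.

\begin{lem}\label{lem:transport}
Let $\nu$ be finitely supported, and let $B,B_0,B_1,B_2$ be symmetric.
\begin{enumerate}
\item If $B_0^4\subset B$, then for every probability measure $\nu'$,
\[
\int\log\nu'[B_1;x]\,d\nu(x)\le W(\nu;B)+\log\frac{\vol(B_0B_1)}{\vol(B_0)}.
\]
\item $W(\nu;B_1)+W(\nu;B_2)\le W(\nu;B_1^2\cap B_2^2)+W(\nu;B_2B_1^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde\nu$ be the $\Gamma$-invariant lift of $\nu$ to $L$, so that $\nu[B;g\Gamma]=\tilde\nu(Bg)$. If $PP^{-1}\subset B$, then $P\subset Bg$ for every $g\in P$, and so
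\begin{equation}\label{eq:piece}
\int_P\frac{d\tilde\nu(g)}{\tilde\nu(Bg)}\le1 .
\end{equation}

(1) By unfolding,
\[
\int\frac{\nu'[B_1;x]}{\nu[B;x]}\,d\nu(x)=\int_\Y\int_{B_1g'}\frac{d\tilde\nu(g)}{\tilde\nu(Bg)}\,d\nu'(g'\Gamma).
\]
The set $B_1$ is covered by at most $\vol(B_0B_1)/\vol(B_0)$ right translates of $B_0^2$. Apply \eqref{eq:piece} to each of them, and then Jensen's inequality.

(2) By Jensen's inequality it suffices to show that
\[
\int\frac{\tilde\nu(B_1g)\,\tilde\nu(B_2g)}{\tilde\nu((B_1^2\cap B_2^2)g)\,\tilde\nu(B_2B_1^2g)}\,d\nu(g\Gamma)\le1 .
\]
Write the numerator as an integral over $g_1\in B_1g$ and $g_2\in B_2g$, and unfold so that $g_1\Gamma$ is the outer variable. We have $g_2\in B_2B_1g_1\subset B_2B_1^2g$, so the second factor in the denominator is at least $\tilde\nu(B_2B_1g_1)$. For fixed $g_1,g_2$, integrate over $g\in P=B_1g_1\cap B_2g_2$ using \eqref{eq:piece}. What remains is the integral of $\tilde\nu(B_2B_1g_1)^{-1}$ over $g_2\in B_2B_1g_1$, which is $1$.
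\end{proof}

A \emph{body} is a compact convex symmetric neighborhood $\Omega$ of $0$ in $\mf l$. It is \emph{small} if it lies in the ball of radius $\e_0$ and $[\Omega,\Omega]\subset\e_0\Omega$. By the Campbell--Hausdorff formula we can fix $\e_0$ so that, for small $\Omega$,
\[
\exp(s_1\Omega)\cdots\exp(s_4\Omega)\subset\exp\big(2(s_1+\dots+s_4)\Omega\big)\qquad(0\le s_i\le10),
\]
and so that $\exp$ is injective with Jacobian $\asymp1$ on the ball of radius $100\e_0$. The \emph{deficiency} of $\nu$ is
\[
D(\nu;\Omega)=W(\nu;\exp\Omega)-\log\vol\Omega .
\]
It measures the amount by which the entropy of $\nu$ at scale $\Omega$ falls short of the maximum.

For random variables $x\in\Y$ and $\zeta$ taking finitely many values, $D(x;\Omega)$ is the deficiency of the law of $x$, and $D(x\,|\,\zeta;\Omega)$ is the average deficiency of its conditional laws. We write $I$ for mutual information. We will use the inequality
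\begin{equation}\label{eq:gibbs}
\EE_{\nu_1}g\le\KL(\nu_1\|\nu_2)+\log\EE_{\nu_2}e^g,
\end{equation}
where $\KL$ is relative entropy.

\begin{lem}\label{lem:D}
Let $\Omega,\Omega'$ be small bodies.
\begin{enumerate}
\item If $\exp(\Omega)\operatorname{supp}\nu\subset\mathcal Z$, then $D(\nu;\Omega)\ge-\log\vol\mathcal Z-C$. In particular $D(\nu;\Omega)\ge-C$.
\item If $\Omega\subset\Omega'$, then $D(\nu;\Omega')-C\le D(\nu;\Omega)\le D(\nu;\Omega')+\log\frac{\vol\Omega'}{\vol\Omega}$. Hence the deficiencies for two small bodies which are comparable within a factor $T$ differ by at most $C(1+\log T)$.
\item $D(g_*\nu;\Ad(g)\Omega)=D(\nu;\Omega)$ for $g\in L$. If $x'\in\exp(\Omega)x$ almost surely, then $D(x';\Omega)\le D(x;\Omega)+C$.
\item $D(x\,|\,\zeta;\Omega)-C\le D(x\,|\,\zeta,\zeta';\Omega)\le D(x\,|\,\zeta;\Omega)+I(x;\zeta'\,|\,\zeta)$.
\item Let $\Omega_1,\dots,\Omega_p$ be coordinate boxes in one basis of $\mf l$, and let $\Omega_1^*\subset\dots\subset\Omega_p^*$ be obtained by sorting the side lengths in each coordinate. If all boxes between $\Omega_1^*$ and $\Omega_p^*$ are small, then $\sum D(\nu;\Omega_i)\le\sum D(\nu;\Omega_i^*)+Cp^2$.
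\end{enumerate}
\end{lem}

\begin{proof}
For $\Omega\subset\Omega'$, Lemma \ref{lem:transport}(1) with $B_0=\exp(\Omega/8)$ gives
\begin{equation}\label{eq:doubling}
\int\log\nu'[\exp(10\Omega');x]\,d\nu(x)\le W(\nu;\exp\Omega)+\log\frac{\vol\Omega'}{\vol\Omega}+C .
\end{equation}
For (1), take for $\nu'$ the normalized volume on $\mathcal Z$. For (2), take $\nu'=\nu$, and use that $W$ is monotone in $B$.

The first part of (3) holds because $L$ is unimodular. If $\nu,\nu'$ are the laws of $x,x'$ and $B=\exp\Omega$, then $\nu'[B;x']\le\nu[B^3;x]$, and the second part follows from \eqref{eq:doubling}.

In (4) we may assume that $\zeta$ is constant. Let $\nu$ be the law of $x$ and $\nu_{\zeta'}$ its conditional law. The first inequality is \eqref{eq:doubling} for the pair $(\nu_{\zeta'},\nu)$. The ratio $\nu_{\zeta'}[B;x]/\nu[B;x]$ has mean $1$ under the product of the laws of $x$ and $\zeta'$, so the second follows from \eqref{eq:gibbs}.

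For $p=2$, (5) follows from Lemma \ref{lem:transport}(2) and \eqref{eq:doubling}, since $B_1^2\cap B_2^2\subset\exp(4\Omega_1^*)$, $B_2B_1^2\subset\exp(6\Omega_2^*)$, and sorting preserves the product of the volumes. In general, $\binom p2$ such operations sort all the coordinates at once.
\end{proof}

\subsection{The main inequality}
Fix $k\le d$ with $H_k\subset L$, and put $n=k+1$. Decompose
\[
\mf l=\mf h\oplus\mf n^+\oplus\mf n^-\oplus\mf z .
\]
Here $\mf h$ is the Lie algebra of $H_k$ and $\mf z$ is its centralizer. The space $\mf n^+$ is spanned by the $E_{ab}\in\mf l$ with $a\notin I_k$, $b\in I_k$, and $\mf n^-$ by those with $a\in I_k$, $b\notin I_k$. For $\br=(r_0,r_+,r_-,r_z)$, let $\Omega(\br)$ be the product of the balls of radii $e^{-r_0},e^{-r_+},e^{-r_-},e^{-r_z}$ in these four spaces. We abbreviate $D(\,\cdot\,;\Omega(\br))$ to $D(\,\cdot\,;\br)$, and $(r,r,r,r)$ to $r$.

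Call $\br$ \emph{$M$-admissible} if $e^M\Omega(\br)$ is small. Then every body between $e^{-M/3}\Omega(\br)$ and $e^{M/3}\Omega(\br)$ is small. If $r$ is large and all entries of $\br$ lie in $[0.9r,1.1r]$, then $\br$ is $r/2$-admissible. If $L=L_k$, then $\mf l=\mf h\oplus\mf n^+$ with $\mf n^+$ an abelian ideal, and $(r_0,r_+)$ is $(\min(r_0,r_+)-C)$-admissible.

Let $Z=(Z_0,Z_+,Z_-,0)$ be the random vector with the following law:
\[
\begin{array}{c|ccccc}
(Z_0,Z_+,Z_-)&(n,k,1)&(0,k,1)&(0,-1,1)&(0,-1,-k)&(-n,-1,-k)\\\hline
n(n+1)\times\text{probability}&n&1&(n+1)(n-2)&1&n
\end{array}
\]
Note that $\EE Z=0$.

Let $\tau\ge0$ and $m\ge1$, and write $\omega|\tau=w$ and $\omega|(\tau+nm)=wv$. Let $x\in\Y$ and $\zeta$ be functions of $w$, and let $x'\in\Y$ be a function of $wv$. We call $(x,\zeta)\to x'$ an \emph{$H_k$-step of length $m$ and accuracy $\Omega$} if $\zeta$ determines both $\varrho_w$ and a matrix $\hat O\in\mathrm O(d)$ such that
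\begin{equation}\label{eq:stepdef}
x'\in\exp(\Omega)\,a_k(m)u(Y)x,\qquad Y=e^\tau\varrho_w\,\pi_k\hat Ob_v .
\end{equation}

From now on, deficiencies of random variables are computed with respect to
\[
\QQ=\PP(\,\cdot\mid\cE),\qquad\text{and we put}\quad\kappa=-\log\PP(\cE),
\]
where $\cE$ is an event of positive probability. Constants never depend on $\cE$. Let $\KL_\tau$ be the relative entropy of the $\QQ$-law of $\omega|\tau$ with respect to its $\PP$-law. It is non-decreasing in $\tau$ and lies in $[0,\kappa]$.

\begin{thm}\label{thm:step}
There is $C$ such that, if $\br$ is $Cm$-admissible and $(x,\zeta)\to x'$ is an $H_k$-step of length $m$ and accuracy $\Omega(\br)$, then
\[
D(x'\,|\,\zeta,v;\br)\le\EE_Z\,D(x\,|\,\zeta;\br+mZ)+C\big(1+\KL_{\tau+nm}-\KL_\tau\big).
\]
\end{thm}

The proof is given in \S\ref{sec:step}. Iterating the inequality gives the following.

\begin{cor}\label{cor:persist}
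Let $(x_j,\zeta_j)\to x_{j+1}$, $0\le j<J$, be consecutive $H_k$-steps of length $m$ and accuracy $\Omega(2r)$, with words $v_j$ and $\zeta_{j+1}=(\zeta_j,v_j)$. If $r\ge Cm\sqrt J$, then
\[
D(x_J\,|\,\zeta_J;r)\le D(x_0\,|\,\zeta_0;r)+C\big(m\sqrt J+J+\kappa\big).
\]
\end{cor}

\begin{proof}
Put $R=m\sqrt J$ and $D_j(\Delta)=D(x_j\,|\,\zeta_j;r+\Delta)$ for $\Delta\in\R^4$. With the Euclidean norm, set
\[
V_j=\sup_{\|\Delta\|\le r/10}\big(D_j(\Delta)-\|\Delta\|^2/R\big).
\]
By Lemma \ref{lem:D}(2), $D_j(\Delta)\le D_j(0)+C(1+\|\Delta\|)$. So $D_j(0)\le V_j\le D_j(0)+CR$, and the supremum may be restricted to $\|\Delta\|\le CR$. For such $\Delta$ we have $\|\Delta+mZ\|\le r/10$ and, as $\EE Z=0$, also $\EE\|\Delta+mZ\|^2\le\|\Delta\|^2+Cm^2$. Theorem \ref{thm:step} therefore gives
\[
V_{j+1}\le V_j+C(m^2/R+1+\kappa_j),
\]
where the increments $\kappa_j$ of $\KL$ add up to at most $\kappa$. Now sum over $j$.
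\end{proof}

\section{Deducing Theorem \ref{thm:general} from Theorem \ref{thm:step}}\label{sec:deduce}

For $t\in\R^d_{\ge0}$ we have $a_tu(y)a_t^{-1}=u(A_ty)$, where $A_t=\diag(e^{t_i+|t|})$. Put $\tau(t)=|t|+\max t_i$, and define the \emph{truncated position}
\[
x_t=a_tu(b_{\omega|\tau(t)})z .
\]
The next proposition passes from equal to arbitrary weights. We state it in a conditional form, for use in \S\ref{sec:dioph}, and for all the spaces $\Y$, for use in \S\ref{sec:walls}.

\begin{prop}\label{prop:upgrade}
Let $\Y=L_k/\Gamma$ and $c_1>0$. For every sufficiently small $\e>0$ there are $C,c>0$ with the following property. Let $z\in\Y$, let $t=(t_1,\dots,t_k,0,\dots,0)$ with $t_1\ge\dots\ge t_k>0$, and suppose that $\lambda:=t_k\ge C|t|^{2/3}$. Assume that
\begin{equation}\label{eq:hyp}
\big|\EE\,\psi(O_{\omega|(k+1)\mu})f(x_{\mu\one_k})\big|\le\cS(f)e^{-c_1\lambda}
\end{equation}
for all $\mu\in[\lambda/2,\lambda]$, all $f$ of mean zero, and all $\psi$ with $\|\psi\|_{\rm Lip}\le1$. If $\cO$ is finite, assume this only for $\psi=1$. Then, for $f$ of mean zero,
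\[
\EE\,\Big|\EE\big[f(a_tu(\bs)z)\ \big|\ \omega|(\tau(t)-\e\lambda)\big]\Big|\le C\cS(f)e^{-c\lambda}.
\]
\end{prop}

\begin{proof}
The hypothesis on $\lambda$ forces $\lambda$ to be large. Let $m=\e\lambda/(k+1)$ and $t^*=t-m\one_k$, so that $\tau(t^*)=\tau(t)-\e\lambda$. For $1\le j\le k$ define $t^{(j)}$ by $t^{(j)}_i=\min(t^*_i,t^*_j)$. Then
\[
t^{(k)}=t_k^*\one_k,\qquad t^{(j)}=t^{(j+1)}+(t_j-t_{j+1})\one_j,\qquad t^{(1)}=t^* .
\]
Let $r_j=C_1^jm$, where $C_1$ is a large constant independent of $\e$.

Let $\mathcal N$ be a maximal $e^{-r_{k+1}}$-separated subset of $\cO$. Put $w^0=\omega|\tau(t^{(k)})$, and let $\hat O^0\in\mathcal N$ be a point nearest to $O_{w^0}$. For a longer prefix $w=w^0v$ define the \emph{state} $\zeta=(\varrho_{w^0},\hat O^0,v)$. It determines $\varrho_w$ and the matrix $\hat O=\hat O^0O_v$, which is within $e^{-r_{k+1}}$ of $O_w$. Let $D_j$ be the deficiency of $x_{t^{(j)}}$ at scale $r_j$, conditioned on the state at that time. (The bodies $\Omega(r)$ attached to different $H_j$ are comparable, so the choice among them affects $D_j$ only by $O(1)$.)

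Let $\cG$ be the event $\inj(x_{t^{(k)}})\ge e^{-m}$. By \eqref{eq:hyp}, $\PP(\cG^c)\le Ce^{-cm}$. In Steps 1 and 2, $\cE$ is an arbitrary event of positive probability contained in $\cG$.

\medskip
\noindent\textbf{Step 1. $D_k\le\kappa+C\log\lambda$.}
For $O\in\mathcal N$ let $\psi_O$ be a Lipschitz bump which equals $1$ on the ball of radius $e^{-r_{k+1}}$ about $O$ and vanishes outside twice that ball. If $\cO$ is finite, take $\psi_O=1$ instead. In both cases the numbers $\varpi(O)=\EE\psi_O(O_{w^0})+|\mathcal N|^{-1}$ have sum at most $C$. If $\e$ is small, \eqref{eq:hyp} gives, for all $x$,
\[
\PP\big(\hat O^0=O,\ x_{t^{(k)}}\in\exp(\Omega(r_k))x\big)\le C\varpi(O)\vol\Omega(r_k).
\]
We have $\QQ\le e^\kappa\PP$, and on $\cG$ there are no multiplicities. So, by Jensen's inequality,
\[
D_k\le\kappa+C+\EE_\QQ\log\frac{\varpi(\hat O^0)}{\QQ(\zeta)}\le\kappa+C+\log\sum_\zeta\varpi(\hat O^0)\le\kappa+C\log\lambda ,
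\]
because $\varrho_{w^0}$ takes at most $\lambda^C$ values.

\medskip
\noindent\textbf{Step 2. $D_j\le D_{j+1}+C(\kappa+|t|^{2/3})$ for $j<k$.}
Let $t'$ and $t''=t'+m'\one_j$ lie on the segment from $t^{(j+1)}$ to $t^{(j)}$. Then $\tau(t'')=\tau(t')+(j+1)m'$, and if $w$ and $wv$ are the corresponding prefixes,
\begin{equation}\label{eq:move}
x_{t''}=a_j(m')\,u(\varrho_wA_{t'}O_wb_v)\,x_{t'},\qquad\|\varrho_wA_{t'}\|\le1 .
\end{equation}

We begin with one jump from $t'=t^{(j+1)}$. Its length is $m'=t_j-t_{j+1}$ if this is at most $4r_j$, and $m'=3r_j$ otherwise. Let $g$ be the group element in \eqref{eq:move} with $\hat O$ in place of $O_w$; it is a function of $(\zeta,v)$. If $C_1$ is large, then $x_{t''}\in\exp(\Omega(r_j))gx_{t'}$, and $\Ad(g)\Omega(r_{j+1})$ is a small body contained in $\Omega(r_j)$. Since the $\PP$-law of $v$ given $w$ depends only on $\zeta$, we have $I(w;v\,|\,\zeta)\le\kappa$ under $\QQ$. Lemma \ref{lem:D}(2)--(4) now gives
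\[
D(x_{t''}\,|\,\zeta,v;r_j)\le D(x_{t'}\,|\,\zeta,v;r_{j+1})+C\le D_{j+1}+\kappa+C .
\]

If the segment is not exhausted, its remaining length is some $T\in[r_j,|t|]$. Cut it into $J=\lceil T^{2/3}\rceil$ equal pieces, of length $m'\le T^{1/3}$. On these pieces, the last $d-j$ coordinates of $\varrho_wA_{t'}O_wb_v$ are $O(e^{-3r_j})$. Hence \eqref{eq:move} describes consecutive $H_j$-steps of accuracy $\Omega(2r_j)$. As $r_j\ge C|t|^{2/3}$, Corollary \ref{cor:persist} completes Step 2.

\medskip
\noindent\textbf{Step 3. Conclusion.}
Assume $\cS(f)=1$. Let $w=\omega|\tau(t^*)$, with state $\zeta$. The conditional expectation in the statement is $F_\zeta(x_{t^*})+O(e^{-m})$, where
\[
F_\zeta(x)=\int f\big(a_k(m)u(\varrho_w\pi_kA_{t^*}\hat Oy)x\big)\,d\theta(y).
\]
By Lemmas \ref{lem:poly} and \ref{lem:gap}, the set $\mathcal Z_\zeta=\{|F_\zeta|>e^{-\beta m/2}\}$ has volume at most $Ce^{-\beta m}$. Take
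\[
\cE=\cG\cap\{|F_\zeta(x_{t^*})|>2e^{-\beta m/2}\},
\]
which we may assume has positive probability. On $\cE$ we have $\exp(\Omega(r_1))x_{t^*}\subset\mathcal Z_\zeta$ if $C_1$ is large, since $\cS(F_\zeta)\le Ce^{Cm}$. Lemma \ref{lem:D}(1) and Steps 1 and 2 yield
\[
\beta m-C\le D_1\le C(\kappa+|t|^{2/3}).
\]
Thus $\kappa\ge cm$. So $|F_\zeta(x_{t^*})|\le2e^{-\beta m/2}$ outside an event of probability $Ce^{-cm}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
After conjugating by a signed permutation matrix, we may assume $t_1\ge\dots\ge t_d$. The estimate is trivial, for suitable constants, if $t_d\le C|t|^{2/3}$ or $\inj(z)\le e^{-ct_d}$. Otherwise Proposition \ref{prop:seed} gives \eqref{eq:hyp} with $k=d$, and Proposition \ref{prop:upgrade} applies.
\end{proof}

\section{Deducing Theorem \ref{thm:dioph}}\label{sec:dioph}

We follow the Borel--Cantelli scheme of \cite{KM99}. The required decorrelation comes from the conditional form of Proposition \ref{prop:upgrade}.

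\begin{prop}\label{prop:BC}
For every weight vector $\sigma$ there is $\delta>0$ with the following property. Let $\mathcal T$ be a uniformly discrete subset of the cone $\{t\in\R^d_{\geq0}:|t-|t|\sigma|\le\delta|t|\}$. Let $f_t:\X_{d+1}\to[0,1]$, $t\in\mathcal T$, satisfy $\cS(f_t)\le C$, $\cS_2(f_t)^2\le C\int f_t$ and $\sum_t\int f_t=\infty$. Then $\sum_tf_t(a_t\Lambda_\bs)=\infty$ for $\theta$-a.e.\ $\bs$.
\end{prop}

\begin{proof}
Put $\bar f_t=f_t-\int f_t$ and $X_t=\bar f_t(a_t\Lambda_\bs)$, and let $|t|\le|t'|$.

If $|t'|\le(1+8\delta)|t|$, then $|t'-t|\le11\delta|t|$. For small $\delta$, Theorem \ref{thm:general} applied to $\bar f_t\cdot(\bar f_{t'}\circ a_{t'-t})$ and \eqref{eq:mixing} give
\[
|\EE X_tX_{t'}|\le Ce^{-c|t-t'|}\Big(\int f_t\int f_{t'}\Big)^{1/2}+Ce^{-c|t'|}.
\]

Otherwise $\tau(t')-\tau(t)\ge|t'|-|t|-2\delta|t'|\ge2\delta|t'|$. For $\e\le\delta$, the variable $X_t$ is then within $Ce^{-\delta|t'|}$ of a bounded function of $\omega|(\tau(t')-\e\lfloor t'\rfloor)$. So Proposition \ref{prop:upgrade} gives $|\EE X_tX_{t'}|\le Ce^{-c|t'|}$.

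Summing, $\EE(\sum_{|t|\le T}X_t)^2\le C(1+\sum_{|t|\le T}\int f_t)$, and Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dioph}]
For (3), take $\mathcal T=\N\sigma$ and $f_t=f$, a bump function supported in a given member of a countable base of the topology.

\emph{Divergence.} We may assume $\Psi(q)\le1/q$. Put $\e_j=(2^j\Psi(2^j))^{1/(d+1)}$ and $T_j=\log(2^j/\e_j)$. Then $T_{j+1}-T_j\ge c$. Discard those $j$ with $\e_j<1/j$; this does not affect the divergence of $\sum\e_j^{d+1}$ or of $\sum j^{d-1}\e_j^{d+1}$.

Consider the indicator of the set of lattices having a nonzero vector of supremum norm at most $\e_j/2$, and let $f_j$ be its convolution with a fixed smooth probability density supported near the identity. Then $\cS(f_j)\le C$ and $\cS_2(f_j)^2\le C\int f_j\asymp\e_j^{d+1}$, see \cite{KM99}. If $t\in\R^d_{\ge0}$, $|t|=T_j$ and $f_j(a_t\Lambda_\bs)>0$, then there is $1\le q\le2^j$ with
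\[
\langle qs_i\rangle<\e_je^{-t_i}\quad(1\le i\le d),\qquad\text{and}\qquad\prod_i\e_je^{-t_i}=\Psi(2^j)\le\Psi(q).
\]
For (1), apply Proposition \ref{prop:BC} with one $t$ for each large $j$, defined by $\e_je^{-t_i}=\Psi(2^j)^{\sigma_i}$; note that $t=T_j\sigma+O(\log j)$. For (2), use for each large $j$ a $1$-separated set of $\asymp j^{d-1}$ points of the cone with $|t|=T_j$. Almost surely all $s_i$ are irrational, so infinitely many different $q$ arise.

\emph{Convergence.} We may assume $\Psi(q)\ge q^{-1}(\log3q)^{-d-1}$. A solution with $2^j\le q<2^{j+1}$ satisfies $\langle qs_i\rangle\le e^{-t_i}$ for all $i$, for some $t\in\R^d_{\ge0}$ with $e^{-|t|}\asymp\Psi(2^j)$; in particular $|t|\asymp j$. In (1) we take $t=-\sigma\log\Psi(2^j)$. In (2) we take $t\in\Z^d$, which leaves $O(j^{d-1})$ possibilities. The lattice $a_t\Lambda_\bs$ then meets $[-1,1]^d\times[\e,2\e]$, where $\e=2^je^{-|t|}$.

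The indicator of this condition has a smooth majorant $f\le1$, with $\cS(f)\le Cj^C$, which vanishes unless the lattice meets $[-2,2]^d\times[\e/2,3\e]$. We have $\int f\le C\e$ by Siegel's formula, and $\int_{[0,1]^d}f(a_t\Lambda_\bs)\,d\bs\le C\e$ by summing over $1\le q\le3\cdot2^j$. By Theorem \ref{thm:general} in case (1), and by \eqref{eq:lebesgue} in case (2), the condition has probability at most $C2^j\Psi(2^j)+Ce^{-cj}$. The Borel--Cantelli lemma applies.
\end{proof}

\section{Sorting Random Boxes: Proof of Theorem \ref{thm:step}}\label{sec:step}

Write $I=I_k$, and let $\mf t$ be the diagonal subalgebra of $\mf h$. Consider $n(n+1)$ vectors $Y_{li}\in\R^k$, indexed by $0\le l\le n$ and $i\in I$. Let $g_l$ be the endomorphism of $\R^I$ with $g_l\be_i=(-Y_{li},1)$. Define a polynomial in the $Y_{li}$ by
\[
P=\prod_l\det g_l\cdot\det\Big(\mf t^{\,n+1}\to\mf h,\quad(T_l)\mapsto\sum_lg_lT_l\operatorname{adj}(g_l)\Big).
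\]
Both spaces have dimension $n^2-1$. Thus $P\ne0$ means that the $g_l$ are invertible and that $\mf h$ is the direct sum of the Cartan subalgebras $\mf t_l=g_l\mf tg_l^{-1}$.

\begin{lem}\label{lem:cartan}
$P$ is not the zero polynomial.
\end{lem}

\begin{proof}
Rescaling the columns of $g$ does not change $g\mf tg^{-1}$, so the tuples $(\mf t_l)$ are dense among all tuples of conjugates of $\mf t$. It suffices to find $n+1$ conjugates that span $\mf h$. For $i\in I$ let $X_i=\sum_{b\in I\smallsetminus\{i\}}E_{ib}$. Then $X_i^2=0$, and for $T\in\mf t$,
\[
(1+X_i)T(1+X_i)^{-1}=T+\sum_{b\ne i}(T_{bb}-T_{ii})E_{ib}.
\]
Hence $\mf t$ and these $n$ conjugates span $\mf h$.
\end{proof}

\begin{lem}\label{lem:sort}
Suppose $|Y_{li}|\le C$ and $\br$ is $Cm$-admissible. Put $\Theta=\min(m,\log^+|P|^{-1})$ and $\Omega_{li}=\Ad\big(u(-Y_{li})a_k(-m)\big)\Omega(\br)$. Then for every finitely supported $\nu$,
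\[
\frac1{n(n+1)}\sum_{l,i}D(\nu;\Omega_{li})\le\EE_ZD(\nu;\br+mZ)+C(1+\Theta).
\]
\end{lem}

\begin{proof}
All the bodies below are comparable to $\Omega(\br)$ within a factor $e^{Cm}$, and so are small. If $\Theta=m$, the claim follows from Lemma \ref{lem:D}(2). Otherwise the $g_l^{-1}$, and the projections associated with $\mf h=\bigoplus\mf t_l$, have norm at most $Ce^{C\Theta}$. Write $\approx$ for bodies comparable within a factor $Ce^{C\Theta}$. Exchanging two such bodies changes the deficiency by at most $C(1+\Theta)$. The group $\mathrm{GL}(\R^I)$ acts on $\mf l$ by conjugation and preserves the four summands. So $\Ad(q)\Omega(\br')\approx\Omega(\br')$ for every $\br'$ whenever $q\in\mathrm{GL}(\R^I)$ and $\|q^{\pm1}\|\le Ce^{C\Theta}$.

\medskip
\noindent\textbf{Step 1. A common basis for fixed $l$.}
Let $a^{(i)}\in H_k$ be diagonal, with entry $e^{-km}$ at $i$ and $e^m$ at the other indices of $I$. The matrix $p=g_l^{-1}u(-Y_{li})$ sends the last basis vector to $\be_i$. Consequently each entry of $q=a^{(i)}p\,a_k(-m)$ is at most the corresponding entry of $p$ in absolute value, and $\det q=\det p$. So $\|q^{\pm1}\|\le Ce^{C\Theta}$. Since $u(-Y_{li})a_k(-m)=g_l(a^{(i)})^{-1}q$, we get
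\[
\Omega_{li}\approx\Ad(g_l)\Ad(a^{(i)})^{-1}\Omega(\br).
\]
Take bases of $\mf t$ and $\mf z$ together with the off-diagonal $E_{ab}$ in $\mf h\oplus\mf n^+\oplus\mf n^-$, and apply $\Ad(g_l)$. In this basis each $\Omega_{li}$ is, up to $\approx$, a box. Say that a side has \emph{shift} $s$ if it is $e^{-sm}$ times the corresponding radius of $\Omega(\br)$. The shifts vanish on $\mf t_l$ and $\mf z$, and the shift along $\Ad(g_l)E_{ab}$ is
\begin{itemize}
\item in $\mf h$: $n$ if $b=i$, $-n$ if $a=i$, and $0$ otherwise;
\item in $\mf n^+$: $k$ if $b=i$, and $-1$ otherwise;
\item in $\mf n^-$: $-k$ if $a=i$, and $1$ otherwise.
\end{itemize}

\noindent\textbf{Step 2. Sorting over $i$.}
Apply Lemma \ref{lem:D}(5) for each $l$. Let $\mf t_l^\perp\subset\mf h$ be the orthogonal complement of $\mf t_l$ for the trace form; it is spanned by the $\Ad(g_l)E_{ab}\in\mf h$ with $a\ne b$. The sorted boxes have constant shifts on $(\mf t_l^\perp,\mf n^+,\mf n^-)$. These are $(n,k,1)$ for the first box, $(-n,-1,-k)$ for the last, and $(0,-1,1)$ for the $n-2$ others. The latter boxes are $\approx\Omega(\br+m(0,-1,1,0))$.

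\medskip
\noindent\textbf{Step 3. Sorting over $l$.}
Up to $\approx$, the $\mf h$-part of the first box is the sum of the $e^{-r_0}$-ball of $\mf t_l$ and the $e^{-r_0-nm}$-ball of $\mf h$. In a basis adapted to $\mf h=\bigoplus\mf t_l$, it is therefore a box with shift $0$ on $\mf t_l$ and shift $n$ on the other summands. The parts in $\mf n^\pm$ and $\mf z$ are balls independent of $l$. Sorting these $n+1$ boxes gives $\Omega(\br+m(0,k,1,0))$ once and $\Omega(\br+m(n,k,1,0))$ exactly $n$ times.

Similarly, the $\mf h$-part of the last box is the sum of the $e^{-r_0+nm}$-ball of $\mf t_l^\perp$ and the $e^{-r_0}$-ball of $\mf h$. In the dual basis for the trace form, $\mf t_l^\perp$ is the sum of all blocks except the $l$-th. Sorting gives $\Omega(\br+m(0,-1,-k,0))$ once and $\Omega(\br+m(-n,-1,-k,0))$ exactly $n$ times. These are the multiplicities in the law of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
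Put $\kappa'=\KL_{\tau+nm}-\KL_\tau$. Let $\PP_\zeta$ be the $\PP$-law of $v$ given $w$, which depends only on $\zeta$. By the chain rule, $\kappa'=\EE_\QQ\KL(\QQ(v\in\cdot\,|\,w)\,\|\,\PP_\zeta)$.

Sample $w$ from $\QQ$ and then, independently given $w$, words $\vec v=(v_{li})$ with law $\QQ(v\in\cdot\,|\,w)$. Then
\begin{equation}\label{eq:info}
I(w;\vec v\,|\,\zeta)+\EE\,\KL\big(\text{law of $\vec v$ given $\zeta$}\ \big\|\ \PP_\zeta^{\otimes n(n+1)}\big)=n(n+1)\kappa' .
\end{equation}
Define $Y_{li}$ from $(\zeta,v_{li})$ by \eqref{eq:stepdef}. By Lemma \ref{lem:cartan}, $P$ is a polynomial in the $b_{v_{li}}$ of norm at least $c$, uniformly in $\zeta$. By Lemma \ref{lem:poly}, $e^{\alpha\Theta/2}$ has bounded mean under $\PP_\zeta^{\otimes n(n+1)}$. Hence $\EE\Theta\le C(1+\kappa')$, by \eqref{eq:gibbs} and \eqref{eq:info}.

Each pair $(w,v_{li})$ has the law of $(w,v)$. By Lemma \ref{lem:D}(3) and (4),
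\[
D(x'\,|\,\zeta,v;\br)\le D(x\,|\,\zeta,v_{li};\Omega_{li})+C\le D(x\,|\,\zeta,\vec v;\Omega_{li})+C,
\]
where the body $\Omega_{li}$ is a function of the conditioning variables. Average over $(l,i)$ and apply Lemma \ref{lem:sort} to the law of $x$ given $(\zeta,\vec v)$. This gives
\[
D(x'\,|\,\zeta,v;\br)\le\EE_ZD(x\,|\,\zeta,\vec v;\br+mZ)+C(1+\kappa').
\]
Finally, by Lemma \ref{lem:D}(4) and \eqref{eq:info}, removing $\vec v$ costs at most $n(n+1)\kappa'$.
\end{proof}

\section{Torus Bundles and Concluding the Proof of Theorem \ref{thm:walls}}\label{sec:walls}

Throughout this section $\cO$ is finite and $z=\Z^{d+1}$.

\begin{prop}\label{prop:bundle}
For $1\le k\le d$, $\lambda\ge0$ and smooth $f$ on $\Y_k$, we have $|\EE f(x_{\lambda\one_k})-\int_{\Y_k}f|\le C\cS(f)e^{-c\lambda}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:walls} assuming Proposition \ref{prop:bundle}]
We may assume $t_1\ge\dots\ge t_d$. Lebesgue measure on $[0,1]^d$ is a Bernoulli measure with trivial rotation group, so Propositions \ref{prop:upgrade} and \ref{prop:bundle} apply both to it and to $\theta$. Thus for every $\e_k>0$ there is $c_k>0$ such that \eqref{eq:lebesgue} holds with exponent $c_k$ whenever $t_k\ge\e_k|t|$ and $t_i=0$ for $i>k$.

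Take $\e_1=1/d$, and inductively choose $\e_{k+1}$ small in terms of $c_k$. Given $t$, let $k$ be maximal with $t_k\ge\e_k|t|$, and put $t'=\pi_kt$. Then $|t'|\ge|t|/d$ and $\cS(f\circ a_{t-t'})\le Ce^{c_k|t'|/2}\cS(f)$. Applying the previous paragraph to $t'$ and $f\circ a_{t-t'}$ gives \eqref{eq:lebesgue}.

Finally, \eqref{eq:fullcone} holds for Lebesgue measure by \cite{KM12}; the form with $\cS(f)$ is a special case of \cite[Thm.~1.3]{Zh}. By \eqref{eq:lebesgue} it holds for $\theta$.
\end{proof}

\subsection{Reduction to one Fourier mode}
For $k=d$, Proposition \ref{prop:bundle} is contained in Proposition \ref{prop:seed}. Let $k<d$, $n=k+1$ and $H=H_k$. Write $\Y_{k,l}$ for the space $\Y_k$ formed with $k+l$ in place of $d$. A point of $\Y_{k,l}$ is a pair $(\Lambda,\xi)$, where $\Lambda\in\X_n$ is a lattice in $\R^{I_k}=\R^n$ and $\xi:\Lambda\to\R^l/\Z^l$ is a homomorphism. The corresponding lattice is $\{(\bv,y):\bv\in\Lambda,\ y\in\xi(\bv)\}$. The actions of $h\in H$ and $\eta\in\mf n^+=\operatorname{Hom}(\R^n,\R^l)$ are
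\[
h(\Lambda,\xi)=(h\Lambda,\xi\circ h^{-1}),\qquad\exp(\eta)(\Lambda,\xi)=(\Lambda,\xi+\eta|_\Lambda).
\]
We have $\inj(\Lambda,\xi)\ge c\inj(\Lambda)^C$, and $\inj(\Lambda)$ is bounded below by a constant times a power of the length of a shortest vector of $\Lambda$.

Let $Q\ge2$. Fix a nonzero integer $n\times(d-k)$ matrix $\bq$ and $h_0\in H$, both of norm at most $Q$. Fix a smooth function $\varphi$ on $H$ with $|\varphi|\le1$ and $\cS(\varphi)\le Q$, supported in a small ball about the identity on which $h\mapsto hh_0\Z^n$ is injective. With $\mathrm e(y)=e^{2\pi iy}$, define a function on $\Y_{k,n}$ by
\[
\chi(hh_0\Z^n,\xi)=\varphi(h)\,\mathrm e\Big(\sum_{i=1}^n\xi_i(hh_0\be_i)\Big),
\]
extended by zero. Its Lipschitz constant is at most $CQ^C$. Writing $b_{\omega|n\mu}=(b',b'')\in\R^k\times\R^{d-k}$, set
\[
x(\mu)=(\Lambda(\mu),\xi(\mu))=a_k(\mu)u(b',\bq b'')\Z^{k+n+1}\in\Y_{k,n}.
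\]
This is the image of $x_{\mu\one_k}$ under $(\Lambda,\xi)\mapsto(\Lambda,\bq\xi)$.

\begin{lem}\label{lem:mode}
$|\EE\chi(x(\lambda))|\le CQ^Ce^{-c\lambda}$, with constants independent of $Q,\bq,h_0,\varphi$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:bundle} assuming Lemma \ref{lem:mode}]
Proposition \ref{prop:seed} deals with the average of $f$ over the fibers. So assume that this average vanishes and $\cS(f)=1$. Let $Q_0\ge2$. By Proposition \ref{prop:nondiv}, $\inj\Lambda(\lambda)\ge1/Q_0$ outside an event of probability $CQ_0^{-c}$. Cover $\{\inj\ge1/Q_0\}$ by a smooth partition of unity with at most $Q_0^C$ members of norm at most $Q_0^C$, each supported in a small embedded ball about a lattice $h_0\Z^n$ with $\|h_0\|\le Q_0^C$.

Over each ball, expand $f$ in a Fourier series along the fibers. The characters are $\mathrm e(\sum_i(\bq\xi)_i(hh_0\be_i))$ with $\bq\ne0$, and the coefficients are $O(Q_0^C\|\bq\|^{-\ell})$. Up to an error $1/Q_0$ we may discard those with $\|\bq\|>Q_0^C$. Lemma \ref{lem:mode} applies to each remaining term with $Q=Q_0^C$. The total is at most $CQ_0^{-c}+CQ_0^Ce^{-c\lambda}$, and we take $Q_0$ to be a small power of $e^\lambda$.
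\end{proof}

\subsection{Proof of Lemma \ref{lem:mode}}
We may assume that $\lambda$ is large and $Q\le e^{\lambda/100}$. The \emph{state} at time $\mu\leq\lambda$ is $\zeta=(\varrho_w,O_w)$, where $w=\omega|n\mu$. It takes at most $\lambda^C$ values. For $\mu\ge\lambda/2$, $m\le\lambda/(10n)$ and $\omega|n(\mu+m)=wv$, we have
\begin{equation}\label{eq:walk}
x(\mu+m)=\exp(\eta)\,g_v\,x(\mu),\qquad g_v=a_k(m)u(Y),\quad Y=e^{n\mu}\varrho_w\pi_kO_wb_v,
\end{equation}
where $\eta\in\mf n^+$ and $\|\eta\|\le CQe^{km-\mu}\le e^{-\lambda/4}$. We write $\EE_v$ for the average over $v$ with the state fixed.

\medskip
\noindent\textbf{Step 1. Nearby points in a fiber decorrelate.}
\emph{There is $\gamma\in(0,1/4)$ such that for every $\e\in(0,\gamma/2)$ the following holds. If $x=(\Lambda,\xi)$ with $\inj\Lambda\ge e^{-\gamma m}$, and $\eta\in\mf n^+$ satisfies $ce^{(\e-k)m}\le\|\eta\|\le Ce^{(\gamma-k)m}$, then}
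\begin{equation}\label{eq:decor}
\big|\EE_v\,\chi(g_v\exp(\eta)x)\,\overline{\chi(g_vx)}\big|\le CQ^Ce^{-cm}.
\end{equation}

The product vanishes unless $g_v\Lambda=hh_0\Z^n$ with $h\in\operatorname{supp}\varphi$, in which case it equals $|\varphi(h)|^2\mathrm e(\operatorname{tr}(\eta g_v^{-1}hh_0))$. Condition on $\omega|n(\mu+2\gamma m)$. This determines a truncation $Y'$ of $Y$ with $|Y-Y'|\le Ce^{-2n\gamma m}$. Up to $O(e^{-\gamma m})$, the matrix $\eta g_v^{-1}=\eta u(-Y)a_k(-m)$ has last column $\mathbf o=e^{km}\eta(-Y',1)$, and its other columns vanish. So the product is $F(g_v\Lambda)+O(Qe^{-\gamma m})$, where
\[
F(hh_0\Z^n)=|\varphi(h)|^2\,\mathrm e\big((hh_0\mathbf o)_n\big).
\]

We have $|\mathbf o|\le Ce^{\gamma m}$, so $\cS(F)\le CQ^Ce^{C\gamma m}$. By Lemma \ref{lem:poly}, $|\mathbf o|\ge e^{\e m/2}$ outside an event of probability $Ce^{-cm}$. Along a suitable direction in $\mf h$, the phase of $F$ has derivative $\asymp|h_0\mathbf o|$ and second derivative $O(|h_0\mathbf o|)$. One integration by parts gives $|\int F|\le CQ^C/|\mathbf o|$.

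The lattice reached from $\Lambda$ after time $2\gamma m$ has injectivity radius at least $ce^{-C\gamma m}$. Apply Proposition \ref{prop:seed} to the rest of the step, absorbing the bounded scalar factor in \eqref{eq:walk} into the base point. The conditional mean of $F(g_v\Lambda)$ is then $\int F+O(Q^Ce^{C\gamma m-cm})$, with $C,c$ independent of $\gamma$. This proves \eqref{eq:decor} for small $\gamma$.

\medskip
\noindent\textbf{Step 2. Light points contribute little.}
Let $\nu_m$ be the $\PP$-law of $x(\lambda-m)$, and put
\[
\Omega_m^+=\Omega\big(2nm,(k-\gamma)m\big),\qquad\Omega_m^-=\Omega\big(2nm,(k-\e)m\big).
\]
We will only use $m\asymp\lambda$ with $m\le\lambda/(10n)$, and $\delta>0$ will be small compared with $\gamma m/\lambda$. Call $x=(\Lambda,\xi)$ \emph{$m$-light} if
\[
\inj\Lambda\ge e^{-\delta\lambda}\qquad\text{and}\qquad\nu_m[\exp(4\Omega_m^-);x]\le e^{-\e m}\,\nu_m[\exp\Omega_m^+;x].
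\]
\emph{If $\mathcal B$ is an event determined by $\omega|n(\lambda-m)$ on which $x(\lambda-m)$ is $m$-light, then}
\begin{equation}\label{eq:light}
|\EE\,\one_{\mathcal B}\,\chi(x(\lambda))|\le C\lambda^CQ^Ce^{-cm}.
\end{equation}

At the cost of the factor $\lambda^C$, we may assume that the state is constant on $\mathcal B$. Let $\nu'\le\nu_m$ be the image of $\PP|_{\mathcal B}$ under $x(\lambda-m)$, and let $B=\exp\Omega_m^+$. By \eqref{eq:walk}, up to a negligible error the expectation in \eqref{eq:light} is
\[
\frac1{\vol B}\int_{\Y_{k,n}}\Sigma(y)\,dy,\qquad\Sigma(y)=\EE_v\int_{By}\chi(g_vx)\,d\nu'(x).
\]
By the Cauchy--Schwarz inequality, $|\Sigma(y)|^2$ is at most the integral of $|\EE_v\chi(g_v\tilde x)\overline{\chi(g_vx)}|$ over pairs $x,\tilde x\in By$. For such a pair, $\tilde x=h\exp(\eta)x$ with $h\in H$ within $Ce^{-2nm}$ of the identity and $\|\eta\|\le Ce^{(\gamma-k)m}$. Removing $h$ changes $\chi(g_v\tilde x)$ by $O(Q^Ce^{-nm})$.

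If $\tilde x\notin\exp(4\Omega_m^-)x$, then $\|\eta\|\ge ce^{(\e-k)m}$ and \eqref{eq:decor} applies. By lightness, the remaining pairs have mass at most $e^{-\e m}\nu_m[B^2;y]^2$. Hence $|\Sigma(y)|\le CQ^Ce^{-cm}\nu_m[B^2;y]$. Since $\int\nu_m[B^2;y]\,dy=\vol(B^2)\le C\vol B$, we obtain \eqref{eq:light}.

\medskip
\noindent\textbf{Step 3. The fibers have positive dimension.}
\emph{There is $\alpha_1>0$ such that for $\mu\in[3\lambda/4,\lambda]$ and $C\le R\le\lambda/(10n)$ there is an event $\mathcal D$, with $\PP(\mathcal D^c)\le Ce^{-cR}$, such that for all $x^*$ and all $r_0\ge0$,}
\begin{equation}\label{eq:frostman}
\PP\big(\mathcal D,\ x(\mu)\in\exp(\Omega(r_0,R))x^*\big)\le Ce^{-\alpha_1R}.
\end{equation}

Say the first row $\bq_1$ of $\bq$ is nonzero. Put $m=R/(40n^2)$ and $x(\mu-m)=(\Lambda,\xi)$. Let $\mathcal D$ be the event that every nonzero $\bw\in\Lambda$ satisfies $|\bw|\ge e^{-m/2}$, and also $\langle\xi_1(\bw)\rangle\ge e^{-R/2}$ if $|\bw|\le e^{nm}$.

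Suppose the second condition fails, and put $s=R/(4n)$. Contract $\bw$ by $e^{-s}$ and expand the fiber coordinate by $e^{ns}$. We find that $a_tu(b',\bq_1b'')\Z^{n+1}$ has a nonzero vector of length $O(e^{-R/(5n)})$, where
\[
t=(\mu-m-s,\dots,\mu-m-s,\ ns)\in\R^n_{\ge0},\qquad(b',b'')=b_{\omega|n(\mu-m)} .
\]
Replacing $(b',b'')$ by $\bs$ moves this lattice by a bounded element. So Proposition \ref{prop:nondiv} bounds the probability that the second condition fails by $Ce^{-cR}$. It does the same for the first.

Now fix $\omega|n(\mu-m)$ in $\mathcal D$. Let $x^*=(\Lambda^*,\xi^*)$, and let $\bv^*$ be a shortest nonzero vector of $\Lambda^*$, so that $|\bv^*|\le C$. If $x(\mu)\in\exp(\Omega(r_0,R))x^*$, then by \eqref{eq:walk} there is a nonzero $\bw\in\Lambda$ with $|g_v\bw|\le C$ and
\[
|\bw|\le Ce^{km},\qquad\xi_1(\bw)=\xi^*_1(\bv^*)+O(e^{-R}).
\]
On $\mathcal D$ at most one $\bw=(\bw',w_n)$ has the two displayed properties, so $\bw$ does not depend on $v$. From $|g_v\bw|\le C$ we get $|\bw'+w_nY|\le Ce^{-m}$. As $|\bw|\ge e^{-m/2}$, this forces $|w_n|\ge ce^{-m/2}$. So $Y$ lies in a fixed ball of radius $Ce^{-m/2}$, and Lemma \ref{lem:poly} gives \eqref{eq:frostman}.

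\medskip
\noindent\textbf{Step 4. Almost every trajectory passes through a light point.}
We choose constants in the following order.
\begin{itemize}
\item $\gamma'\le\gamma/(2n)$ is small compared with the inverse of the constant in Theorem \ref{thm:step}.
\item $J'\in\N$ satisfies $\alpha_1(k-\gamma+kJ'\gamma')\ge2n\dim H+1$, and $\alpha_2=(n(n+1))^{-J'}$.
\item $J\in\N$ and $\e<\gamma/2$ satisfy $kn^2(1+\gamma')^{-J}+\e/\gamma'\le\alpha_2/2$.
\item $M$ is a sufficiently small constant multiple of $\lambda$, and then $\delta$ is sufficiently small.
\end{itemize}
Put $m_j=(1+\gamma')^{-j}M$ for $0\le j\le J$. Let $\mathcal D$ be the event of Step 3 for $\mu=\lambda-(1+J'\gamma')M$ and $R=(k-\gamma+kJ'\gamma')M$. Let $\cG$ be the event that $\mathcal D$ holds and that $\inj\Lambda(\lambda-m)\ge e^{-\delta\lambda}$ for all
\begin{equation}\label{eq:times}
m\in\{m_0,\dots,m_J\}\cup\{(1+i\gamma')M:0\le i\le J'\}.
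\end{equation}
By Proposition \ref{prop:nondiv}, $\PP(\cG^c)\le Ce^{-c\lambda}$. Let $\cE$ be the event that $\cG$ holds and that $x(\lambda-m_j)$ is not $m_j$-light for any $j$. Splitting according to the first $j$ for which it is light, \eqref{eq:light} gives
\[
|\EE\chi(x(\lambda))|\le CQ^Ce^{-c\lambda}+\PP(\cE).
\]
It remains to prove that $\kappa=-\log\PP(\cE)\ge c\lambda$.

Let $\nu_m^\QQ\le e^\kappa\nu_m$ be the law of $x(\lambda-m)$ under $\QQ=\PP(\,\cdot\mid\cE)$. Since $\dim\mf n^+=n^2$, we can define
\[
\cH(m;r_0,r_+)=-W\big(\nu^\QQ_m;\exp\Omega(r_0,r_+)\big)-r_0\dim H=n^2r_+-D\big(\nu_m^\QQ;(r_0,r_+)\big)+\text{const}.
\]
This plays the role of the entropy of the fiber given the base. We use it only for $m$ as in \eqref{eq:times} and for $r_0,r_+\asymp M$, so that no multiplicities occur on $\cG$. Write $\lesssim$ for an inequality up to an additive error $C(\kappa+\log\lambda)$.

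By Lemma \ref{lem:D}(1) and (2), $\cH\lesssim n^2r_+$, and up to $O(1)$ the function $\cH$ is increasing in $r_+$ and decreasing in $r_0$. Since $M/\lambda$ is small, Proposition \ref{prop:seed} shows that $\Lambda(\lambda-m)$ lies in a given ball of radius $Ce^{-r_0}$ with probability at most $Ce^{-r_0\dim H}$. Hence $\cH\gtrsim0$.

Next, \eqref{eq:walk} is an $H_k$-step, and by Lemma \ref{lem:D}(4) conditioning on the state costs at most $C\log\lambda$. Theorem \ref{thm:step} and $\EE Z=0$ therefore give
\[
\cH(m;\br)\gtrsim\EE_Z\,\cH(m+m';\br+m'Z)\qquad\text{if }1\le m'\le2\gamma'\min(r_0,r_+).
\]
Using monotonicity, or else keeping only the value $(Z_0,Z_+)=(0,k)$, we deduce
\begin{align}
\cH(m;r_0,r_+)&\gtrsim\cH(m+m';r_0+nm',r_+-m'),\label{eq:worst}\\
\cH(m;r_0,r_+)&\gtrsim\tfrac1{n(n+1)}\,\cH(m+m';r_0,r_++km').\label{eq:branch}
\end{align}
The point of \eqref{eq:branch} is that it refines the scale in the fiber without refining the scale in the base.

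Let $\cH_j^\pm$ be the value of $\cH(m_j;\,\cdot\,)$ at the body $\Omega^\pm_{m_j}$. By \eqref{eq:frostman} and the choice of $J'$,
\[
\cH\big((1+J'\gamma')M;2nM,R\big)\gtrsim\alpha_1R-2nM\dim H\ge M .
\]
Applying \eqref{eq:branch} $J'$ times with $m'=\gamma'M$, we get
\begin{equation}\label{eq:positive}
\cH_0^+\gtrsim\alpha_2M .
\end{equation}

On the other hand, no point $x$ in the support of $\nu^\QQ_{m_j}$ is $m_j$-light, so
\[
\nu^\QQ_{m_j}[\exp\Omega^+_{m_j};x]\le e^{\kappa+\e m_j}\,\nu_{m_j}[\exp(4\Omega^-_{m_j});x].
\]
Integrating the logarithm and using \eqref{eq:doubling} gives $\cH_j^-\lesssim\cH_j^++\e m_j$. Also, \eqref{eq:worst} with $m=m_{j+1}$ and $m'=\gamma'm_{j+1}$ gives $\cH_j^+\lesssim\cH_{j+1}^-$, because
\[
2nm_{j+1}+nm'\le2nm_j,\qquad(k-\e)m_{j+1}-m'\ge(k-\gamma)m_j .
\]
Chaining these inequalities,
\[
\cH_0^+\lesssim\cH_J^++\e\sum_{j\ge1}m_j\lesssim kn^2m_J+\e M/\gamma'\le\alpha_2M/2 .
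\]
Comparison with \eqref{eq:positive} gives $\kappa\ge cM-C\log\lambda\ge c\lambda$. This proves Lemma \ref{lem:mode}, and with it Theorem \ref{thm:walls}. \qed

\end{document}
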